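\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\CA{{\mathcal A}}\def\CD{{\mathcal D}}\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}\def\CG{{\mathcal G}}\def\CH{{\mathcal H}}
\def\CJ{{\mathcal J}}\def\CK{{\mathcal K}}\def\CL{{\mathcal L}}
\def\CN{{\mathcal N}}\def\CO{{\mathcal O}}\def\CV{{\mathcal V}}
\def\mQ{{\mathbb Q}}\def\mZ{{\mathbb Z}}\def\mP{{\mathbb P}}
\def\mF{{\mathbb F}}\def\mG{{\mathbb G}}\def\mD{{\mathbb D}}
\def\mM{{\mathbb M}}
\def\rk{{\rm rk}}\def\td{{\rm td}}\def\ch{{\rm ch}}\def\vd{{\rm vd}}
\def\Hom{{\rm Hom}}\def\Ext{{\rm Ext}}\def\Spec{{\rm Spec}}
\def\Pic{{\rm Pic}}\def\Coh{{\rm Coh}}\def\Fl{{\rm Fl}}
\def\pt{{\rm pt}}\def\perf{{\rm perf}}\def\Tr{{\rm Tr}}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}

\begin{document}

\title{On the Tate conjecture for supersingular surfaces and the rational points of Jacobians over function fields of positive characteristic}
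\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective surface over an algebraically closed field of characteristic $p>0$. We prove that if the second crystalline cohomology group of $X$ is purely of slope one, then the Picard number of $X$ equals its second Betti number. Nothing is assumed about $p$, the Kodaira dimension, the geometric genus or the liftability of $X$. This establishes the Tate conjecture for all supersingular surfaces over finite fields. It also gives the conjecture of Birch and Swinnerton-Dyer for the Jacobians over global function fields whose $L$-function is supersingular, in any dimension and any rank.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $X$ be a smooth, projective and connected surface over $k$. Write $\rho(X)$ for the rank of its N\'eron-Severi group and $b_i(X)$ for its Betti numbers. We call $X$ {\it supersingular} if all the slopes of Frobenius on $H^2_{\rm crys}(X/W(k))\otimes\mQ$ are equal to $1$. Divisor classes have slope $1$, so a surface with $\rho(X)=b_2(X)$ is supersingular. The converse is predicted by the Tate conjecture, and it is our main result.

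\begin{theor}\label{THA}
If $X$ is supersingular, then $\rho(X)=b_2(X)$.
\end{theor}

Let now $K$ be the function field of a smooth, projective and geometrically connected curve $S$ over a finite field $\mF_q$.

\begin{theor}\label{THB}
{\rm (a)} Let $X_0$ be a smooth, projective and geometrically connected surface over $\mF_q$. Suppose that each eigenvalue of Frobenius on $H^2(X_{0,\bar\mF_q},\mQ_\ell)$ is $q$ times a root of unity. Then $X_0$ satisfies the Tate conjecture, ${\rm Br}(X_0)$ is finite and the Artin-Tate formula holds.

{\rm (b)} Let $J$ be the Jacobian of a smooth, projective and geometrically connected curve over $K$. Suppose that $q^{1-s}$ is a root of unity for every zero $s$ of $L(J,s)$. Then the rank of $J(K)$ is ${\rm ord}_{s=1}L(J,s)$, the Tate-Shafarevich group of $J$ is finite and the formula of Birch and Swinnerton-Dyer holds.
\end{theor}

Our starting point is the article \cite{R} of R\"ossler. There the points of an abelian variety $A$ over the perfect closure $K^\perf$ are controlled by flat cohomology and by the slopes of the Hodge bundle. The resulting criteria for finite generation were completed by Ambrosi \cite{Am}, and Yuan \cite{Y} related the same circle of ideas to the Tate-Shafarevich group. These methods bound the group of points from above. They leave open whether the points predicted by cohomology exist, and thus do not determine the common rank of $A(K)$ and $A(K^\perf)$. Theorem \ref{THB} (b) determines it for Jacobians with supersingular $L$-function. Note that $J$ itself may be ordinary and non-isotrivial.

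For K3 surfaces, Theorem \ref{THA} is a conjecture of Artin, who proved it in the elliptic case \cite{Ar}. It was settled by Maulik, Charles, Madapusi Pera and Kim \cite{Ma,Ch,MP,KMP}, using the Kuga-Satake construction. That construction extends to certain families with $p_g=1$ \cite{HYZ}, but it is not available for higher geometric genus. The theorem was also known for surfaces dominated by a product of curves, such as Fermat surfaces \cite{T2,SK}. To our knowledge the general case was open. The proof below uses none of these results. It says nothing about surfaces whose $H^2$ has a slope different from $1$.

\medskip
{\bf Outline of the paper.} Suppose that $\rho(X)<b_2(X)$ and choose $x\in H^2(X,\mQ_\ell)$ orthogonal to all divisors, with $x^2\neq0$. On any space of sheaves on $X$, the class $\ch_2$ turns $x$ into a class $\mu\in H^2$. We compute an intersection number involving a high power $\mu^n$ in two ways.

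Step (1). Because $X$ is supersingular, its Brauer classes move in an affine variety $U$ of dimension $\chi(\CO_X)-1+b_1/2$. This is exactly the number of parameters needed to give the space of twisted line bundles a non-zero virtual class. Supersingularity plays no other role.

Step (2). At infinity in $U$, the corresponding Azumaya algebras degenerate to algebras whose centre is purely inseparable over $X$. Certain characteristic classes of a module over such an algebra are supported where the module is singular. Inserting enough of them, we can integrate over the non-proper moduli spaces of twisted sheaves of rank $r$ over $U$.

Step (3). When the polarisation is close to the fibre of a fibration $X\to\mP^1$, elementary modifications along one fibre show that these integrals satisfy a linear recurrence.

Step (4). We compare two fibrations. The difference of the integrals is a sum over walls, and $\mu^n$ kills all the walls except those where a sheaf splits into ranks $1$ and $r-1$. Using $x^2\neq0$, we show that some of these walls contribute.

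Step (5). A contributing wall of minimal discriminant violates the recurrence.

Several of these ideas have a history. The family in Step (1) was discovered by Artin \cite{Ar}, and for K3 surfaces it underlies the twistor lines of Bragg and Lieblich \cite{BL}. The comparison of two fibrations is modelled on the work of G\"ottsche and Zagier on Donaldson invariants for $b_+=1$ \cite{GZ}, and Step (3) is an algebraic analogue of the finite type property of these invariants (see \cite{Mu}). In Step (4) we use a master space, as in \cite{Mo,KL}. A relation obtained by virtual localisation is also tested against a class orthogonal to divisors in the recent proof of Bloch's conjecture for complex surfaces with $p_g=0$ \cite{O}; there the relation comes from Quot schemes. Steps (1) and (2) are what allow us to dispense with the condition $p_g=0$.

Section \ref{sIR} contains the definitions and the intermediate statements. They are proved in sections \ref{sA}, \ref{sJ} and \ref{sC}, and the two theorems are deduced in sections \ref{sTHA} and \ref{sTHB}. The appendices contain the facts about orders needed in Step (2). We use freely the theory of semistable sheaves \cite{HL}, twisted sheaves \cite{Li}, alterations \cite{dJ} and the functoriality of virtual classes of quasi-smooth derived stacks \cite{Kh}.

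\medskip
{\bf Notation.} Cohomology has coefficients in $\mQ_\ell$, with $\ell\neq p$, and Tate twists are trivialised. A class in $H^{2i}$ has {\it degree} $i$ and a Borel-Moore class in $H_{2i}$ has {\it dimension} $i$, where $i\in\frac12\mZ$. Stability means slope stability. Moduli stacks of sheaves are rigidified by the scalars. We write $[Y]$ and $\vd(Y)$ for a virtual class and its dimension.

If $E$ is a family of sheaves of positive rank on $X$, then $\ch(E)$ denotes its Chern character multiplied by $\exp(-c_1(E|_y)/\rk\,E)$, where $E|_y$ is the derived restriction to a point $y\in X(k)$. This class descends to the rigidification. The classes $\ch_i(\gamma):=\int_X\ch_i(E)\gamma$, for $\gamma\in H^*(X)$, are the {\it descendents} of $E$.

\section{Intermediate results}\label{sIR}

From here to the end of section \ref{sTHA}, the surface $X$ is supersingular. Put $g:=b_1(X)/2$.

\subsection{A family of algebras on $X$}\label{ssB}

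Blowing up a point affects neither supersingularity nor $b_2-\rho$. We blow up the base points of two general pencils in a sufficiently ample linear system. We may therefore suppose that there is a finite morphism $X\to\mP^1\times\mP^1$ whose two components have smooth connected general fibres. Fix such fibres $C_0$ and $C_1$. There are exceptional curves $e_0,e_1$ with $e_i\cdot C_j=\delta_{ij}$. Put
$$\CD:=\CO(e_0+e_1),\qquad H:=C_0+C_1,\qquad H_\lambda:=(1-\lambda)C_0+\lambda C_1$$
for rational $\lambda\in[0,1]$. The class $H_\lambda$ is ample if $0<\lambda<1$.

\begin{prop}\label{propB}
There exist $\nu\geq1$, an affine variety $U$ of dimension $\chi(\CO_X)-1+g$, a $\mu_{p^\nu}$-gerbe $\alpha$ on $X\times U$ and an $\alpha^{-1}$-twisted vector bundle $\CV$ of rank $R:=p^{2\nu}$ with the following properties.

{\rm (a)} The gerbe is trivial on $C_0\times U$, on $C_1\times U$ and on $X\times\{0\}$ for some $0\in U(k)$. The Brauer class of $\alpha_t$ vanishes for only finitely many $t\in U(k)$.

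{\rm (b)} There are a smooth projective variety $B$, a dense open $B^\circ\subseteq B$, an alteration $B^\circ\to U$ and a coherent algebra $\CA$ on $X\times B$, equal to $\CE nd(\CV)$ over $B^\circ$, such that the following holds. For each geometric point $b:\Spec\,\Omega\to B$, the generic fibre of $\CA_b$ is a simple algebra of dimension $R^2$ over $\Omega(X)$. Its centre is purely inseparable of degree $i_b^2$ for an integer $i_b$, and $i_b>1$ if $b\notin B^\circ$.
\end{prop}

We fix a power $r$ of $p$ with $r\geq4R$, and we put $s:=r-1$.

\subsection{Modules and their zero-cycles}\label{ssM}

A {\it module} at $b$ is a coherent $\CA_b$-module $\CF$ which is torsion free over $\CO_{X_\Omega}$. For $b\in B^\circ$ we have $\CF=E\otimes\CV_b$ for an $\alpha_b$-twisted sheaf $E$, and we identify $\CF$ with $E$. For any $b$, we divide the numerical Chern character of $\CF$ by that of $\CV_0$ and write the result as $(\rk\,\CF,c_1(\CF),c')$. The {\it discriminant} is $\Delta(\CF):=c_1(\CF)^2-2c'\,\rk\,\CF$. Note that $\rk\,\CF$ is an integer divisible by $i_b$.

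For a submodule $\CG$ with $0<\rk\,\CG<\rk\,\CF$, put
$$\xi(\CG):=\rk(\CF)\,c_1(\CG)-\rk(\CG)\,c_1(\CF).$$
We call $\CF$ {\it $\lambda$-stable} (resp. {\it $\lambda$-semistable}) if $\xi(\CG)\cdot H_\lambda<0$ (resp. $\leq0$) for all such $\CG$. It is {\it $H$-stable with margin $a$} if $\xi(\CG)\cdot H<-a$ for all such $\CG$.

Let $\td(\CF)$ be the least transcendence degree over $k$ of an algebraically closed subfield of $\Omega$ over which the zero-cycle class $\ch_2(\CF)\in{\rm CH}_0(X_\Omega)_\mQ$ is defined.

\begin{prop}\label{propM}
Given $\epsilon>0$ and $a\geq0$, there is a constant $c$ such that the following holds for all $b$, all $\lambda$ and all $\lambda$-semistable modules $\CF$ at $b$ of rank $\leq r$.

{\rm (a)} We have $\Delta(\CF)\geq-c$ and $\td(\CF)\leq(1+\epsilon)\Delta(\CF)+c$.

{\rm (b)} If the Jordan-H\"older factors of $\CF$ have rank $\leq r'$, then
$$\td(\CF)\leq(1+\epsilon)\frac{r'}{\rk\,\CF}\,\Delta(\CF)+c.$$

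{\rm (c)} If $\CF$ is not $H$-stable with margin $a$, the same bound holds with $r'=\rk\,\CF-i_b$.

{\rm (d)} Call $\lambda\in(0,1)$ a {\rm wall} for $\Delta$ if some $\CF$ as above, of discriminant $\leq\Delta$, has a submodule with $\xi(\CG)\cdot H_\lambda=0$ and $\xi(\CG)\cdot C_0\neq0$. There are finitely many walls for each $\Delta$.
\end{prop}

\subsection{Integration against a transcendental class}\label{ssJ}

Assume from now on that $\rho(X)<b_2(X)$. The intersection form is non-degenerate on ${\rm NS}(X)_\mQ$, so we can fix $x\in H^2(X)$ orthogonal to all divisors, with $x^2\neq0$. The letter $n$ will denote a large integer, and the symbols $O(\cdot)$, $o(\cdot)$ refer to $n\to\infty$.

Let $W$ be a smooth projective variety and let $\CF$ be a module over $k(W)$. Extend $R^{-1}\ch_2(\CF)$ to a cycle on $X\times W$ and let it act on $x$. We obtain a class $\mu_W\in H^2(W)$, which does not depend on the extension (see section \ref{sJ}).

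A module is {\it negligible} if $\td(\CF)<n$. Let $Y$ be a separated Deligne-Mumford stack of finite type with a morphism to the stack of modules. We call $Y$ {\it almost proper} if, for every point of $Y$ over the fraction field of a discrete valuation ring, after a finite extension either the point extends to the ring or the module has a negligible flat limit. Let $P_i(Y)$ be the part of lowest weight of the Borel-Moore homology of $Y$ in dimension $i$.

\begin{lemma}\label{lemJ}
If $Y$ is almost proper, there is a unique linear form $\CJ=\CJ_n$ on $P_n(Y)$ such that
$$\CJ(f_*(\gamma|_{W^\circ}))=\int_\gamma\mu_W^n$$
whenever $W^\circ$ is a dense open subset of a smooth projective variety $W$, the morphism $f:W^\circ\to Y$ is proper and $\gamma\in H_{2n}(W)$. This form is compatible with proper push-forward and with the removal of a closed set of negligible modules.
\end{lemma}

We extend $\CJ$ by zero to the other dimensions. We say that $\Delta$ is {\it admissible} for $n$ if $\Delta\leq\frac{2r}{2r-3}n$. By Proposition \ref{propM}, a semistable module of rank $r$ and admissible discriminant is negligible in each of the following cases:
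\begin{itemize}
\item its Jordan-H\"older factors have rank $\leq r-2$;
\item it lies over $B\setminus B^\circ$ and is not $H$-stable with a given fixed margin.
\end{itemize}

\subsection{Four statements on intersection numbers}\label{ssC}

Let $\Delta$ be admissible and let $\lambda\in(0,1)$ not be a wall. Let $M=M^\lambda_\Delta$ be the moduli space over $B$ of $\lambda$-stable modules with rank $r$, numerical first Chern class $c_1(\CD)$ and discriminant $\Delta$, where over $B^\circ$ we require $\det E\simeq\CD$. Write $M^\circ$ and $M^\partial$ for its parts over $B^\circ$ and $B\setminus B^\circ$.

Over $B^\circ$ we have $\xi(\CG)\cdot C_0\equiv-\rk\,\CG\pmod r$, so semistable modules there are stable. Hence $M$ is almost proper, by Langton's theorem. The trace $\Ext^2(E,E)\to H^2(\CO_X)$ is surjective, being dual to an injection. So $M^\circ$ has a natural quasi-smooth derived structure, with
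$$\vd(M^\circ)=\Delta-(r^2-1)\chi(\CO_X)+\dim B.$$

The classes $u_i:=R^{-1}\ch_i(\CF)(\pt)$ are defined on all of $M$. For a power $m$ of $p$ with $r/R\leq m<r$, let $\omega_m$ be the polynomial in the $u_i$ which gives the Chern class $c_{m+1}$ associated with the Chern character $\frac mr(r+u_2+u_3+\cdots)$. Put $\omega:=\prod_m\omega_m$. Fix $\eta>0$ with
$$\eta\deg\omega<\frac1{2s},\qquad\frac rs+2\eta<\frac{2r}{2r-3}.$$
Put $N:=\lfloor\eta n\rfloor$. In what follows $z$ is any class of the form
\begin{equation}\label{eqz}
z=\omega^Nu_2^{a_2}u_3^{a_3}\qquad\text{with}\qquad d:=n+\deg z\leq(r/s+\eta)n.
\end{equation}

\begin{prop}\label{propbd}
If $n$ is large and $\Delta\leq d+N/2$, then $\CJ(z\cap\gamma)=0$ for all $\gamma\in P_*(M^\partial)$. The same holds with $\CD(-aC_i)$ in place of $\CD$, for $0\leq a<r$ and $i=0,1$.
\end{prop}

Every $\gamma\in P_d(M^\circ)$ extends to some $\bar\gamma\in P_d(M)$. By the proposition, ${\mathcal I}(\gamma):=\CJ(z\cap\bar\gamma)$ does not depend on the extension.

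Let $\mD$ be the free graded-commutative algebra on the symbols $\ch_i(\gamma)$ of positive degree, where $i\geq2$ and $\gamma$ runs through a homogeneous basis of $H^*(X)$. It maps to $H^*(M^\circ)$ through the descendents of $E$. Put $u:=\ch_2(\pt)\in\mD$. For $\gamma\in H^j(X)$ we give $\ch_i(\gamma)$ the {\it level} $4-j$, and we add levels in products.

For $\tau\in\mD$ homogeneous of degree $\leq N/4$, define $\Delta$ by $\vd(M^\circ)=d+\deg\tau$ and put
$$\Phi^\lambda(\tau):={\mathcal I}(\tau\cap[M^\circ]).$$
This is zero if $M^\circ$ is empty. We extend $\Phi^\lambda$ linearly, and we write $\Phi^0$, $\Phi^1$ for its values when $\lambda$ is close to $0$, $1$.

\begin{prop}\label{proprec}
There is a monic polynomial $Q$, independent of $n$ and $z$, such that
$$\Phi^0(Q(u)^{l+1}\tau)=\Phi^1(Q(u)^{l+1}\tau)=0$$
whenever $\tau$ has level $\leq l$ and $Q(u)^{l+1}\tau$ has degree $\leq N/4$.
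\end{prop}

A {\it wall datum} is a triple $w=(\xi,j,\Delta')$, where $\xi$ is a numerical divisor class with $(\xi\cdot C_0)(\xi\cdot C_1)<0$ and where $j\geq0$ and $\Delta'$ are integers. Let $\lambda(\xi)$ be defined by $\xi\cdot H_{\lambda(\xi)}=0$.

Let ${\bf P}_\xi\to U$ be the derived moduli space of twisted line bundles $L$ such that $L^r\otimes\CD^{-1}$ has class $\xi$. It is quasi-smooth over $U$ of relative dimension $1-\chi(\CO_X)$, so the pull-back $[{\bf P}_\xi]$ of $[U]$ has dimension $g$. By Proposition \ref{propB} (a), the reduced space is a finite union of copies of the Picard variety, so its actual dimension is also $g$. Therefore
\begin{equation}\label{eqP}
[{\bf P}_\xi]\ \text{is a combination of its components with positive coefficients.}
\end{equation}

Let $F_w$ be the moduli space of triples $(L,I,G)$, where $L\in{\bf P}_\xi$, $I$ is an ideal of colength $j$, and $G$ is an untwisted $\lambda(\xi)$-stable sheaf of rank $s$, determinant $\CD\otimes L^{-r}$ and discriminant $\Delta'$. It is quasi-smooth over ${\bf P}_\xi$. It carries the twisted sheaves $E=L\otimes(I\oplus G)$, of discriminant
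$$\Delta(w)=2rj+\frac rs\Delta'-\frac{\xi^2}s,\qquad\text{and}\qquad\vd(F_w)=2j+\Delta'+O(1).$$
Suppose that $\Delta(w)$ is admissible. By Proposition \ref{propM} (c) applied to $G$, the triples for which $G$ is not $H$-stable with a given margin are negligible. By part (b), so are those for which $G$ is strictly semistable for some $\lambda$. In particular $F_w$ is almost proper.

A polynomial in the descendents of $I$ and $G$ is called {\it tautological}. We say that $w$ is {\it active for $n$} if $\Delta(w)$ is admissible and $\CJ_n(\sigma\cap[F_w])\neq0$ for some tautological $\sigma$.

Let $t$ be a variable of degree $1$. We evaluate the elements of $\mD$ and the classes $u_i=\ch_i(\pt)$ on $F_w$ by the rule
\begin{equation}\label{eqch}
\ch(E)=e^{-t/r}\,\ch(L)\,\big(e^t\ch(I)+\ch(G)\big).
\end{equation}
The results are polynomials in $t$ with tautological coefficients, since $L^r=\CD\otimes(\det G)^{-1}$.

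\begin{prop}\label{propwall}
Let $\tau$ be homogeneous of degree $\leq N/4$ and let $\Delta$ be the associated discriminant. Then
$$\Phi^0(\tau)-\Phi^1(\tau)=\sum_{\Delta(w)=\Delta}{\rm Res}_t\ \CJ\big(z\tau\nu_w\cap[F_w]\big).$$
Here $\nu_w=c_w\,t^{\vd(F_w)-\vd(M^\circ)-1}(1+\nu_{w,1}t^{-1}+\nu_{w,2}t^{-2}+\cdots)$, where $c_w\in\mQ^*$ and $\nu_{w,i}$ is tautological of degree $i$.
\end{prop}

\begin{prop}\label{propact}
For every large $n$ there is a wall datum $w$ which is active for $n$ and satisfies $\Delta(w)\leq\frac rsn+o(n)$.
\end{prop}

\section{Proofs of the statements of subsections \ref{ssB} and \ref{ssM}}\label{sA}

{\it Proof of Proposition \ref{propB}.} By \cite{BO}, the fppf sheaf $\underline H$ associated with $T\mapsto H^2(X\times T,\mu_{p^\nu})$ is an affine group scheme of finite type. For large $\nu$ its dimension is the domino number $T^{0,2}$ \cite[IV.3]{IR}. Crew's formula \cite{Cr} (see also \cite[\S3]{GSY}) reads
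$$T^{0,2}=\chi(\CO_X)-1+g-\sum(1-a),$$
where $a$ runs through the slopes $<1$ of $H^2_{\rm crys}$, with multiplicity. Here the sum is empty.

Let $U$ be the reduced identity component of $\underline H$. We shall replace it several times by a finite integral cover. Recall that such covers kill fppf cohomology classes of positive degree with coefficients in a finite commutative group scheme \cite[Th. 1.1]{Bh}.

The obstructions to lifting $U\to\underline H$ to a class on $X\times U$ lie in $H^2(U,\Pic_X[p^\nu])$ and $H^3(U,\mu_{p^\nu})$, so we obtain $\alpha$ after such a cover. Let $0$ be a point above the origin. The degree of $\alpha$ on $C_i$, in $\mZ/p^\nu$, is zero because $U$ is connected. So the Leray spectral sequence shows that a further cover trivialises $\alpha$ on $C_i\times U$. The last assertion of (a) holds because $U\to\underline H$ is finite and $\Pic(X)/p^\nu$ is a finite group.

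The absolute Frobenius acts on $H^2(\cdot,\mu_{p^\nu})$ as multiplication by $p$. After base change by the $\nu$-th Frobenius of $U$, the gerbe is therefore split by the $\nu$-th relative Frobenius $X'\times U\to X\times U$. This morphism is finite and flat of degree $R$, and we let $\CV$ be the direct image of a twisted line bundle.

Lemma \ref{lemglob} now provides $B$ and $\CA$, with $B\setminus B^\circ$ a divisor. The degree of the centre is a square, because its quotient into $R^2$ is one. Suppose that $i_b=1$ for some $b\notin B^\circ$. Being Azumaya is an open condition, so $\CA$ is Azumaya at the generic point of $X\times B_1$ for some component $B_1$ of $B\setminus B^\circ$. Let $O$ be the local ring of $B$ along $B_1$. By purity \cite{Ce}, the Brauer class of $\alpha$ extends to the regular scheme $X_O$, where it is still killed by $p^\nu$. Line bundles on the generic fibre also extend. By the Kummer sequence, the generic point of $B$ thus extends to an $O$-point of $\underline H$. This is impossible, because $B^\circ\to\underline H$ is proper. \qed

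\medskip
We shall use the following results of Langer (\cite[Cor. 2.5, Th. 4.2, Th. 5.1]{L1} and \cite[Th. 3.3]{L2}).

\begin{itemize}
\item[(L)] Consider torsion free sheaves $\CF$ on $X_\Omega$ of bounded rank, for which $\mu_{\max}-\mu_{\min}$ is bounded with respect to a fixed ample class. Their discriminants are bounded below, and $\dim\Hom(\CF,\CF\otimes L)$ is bounded for each fixed line bundle $L$. If $c_1$ is bounded, then so are $h^0(\CF\otimes L)$ and $h^2(\CF\otimes L)$. If the discriminant is bounded as well, the sheaves form a bounded family.
\end{itemize}

This applies to semistable modules. Indeed $\CA_b$ is a quotient of a fixed sum of line bundles, so a step of the Harder-Narasimhan filtration which is followed by a large gap is a submodule. Langton's theorem and its proof \cite[2.B]{HL} apply to modules without change. Thus stable modules with given numerical invariants form a separated algebraic space of finite type over $B$.

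\medskip
{\it Proof of Proposition \ref{propM}.} If $\CF$ has a filtration whose factors have invariants $(r_i,c_i,\Delta_i)$, then
\begin{equation}\label{eqD}
\frac{\Delta(\CF)}{\rk\,\CF}=\sum_i\frac{\Delta_i}{r_i}-\sum_ir_i\zeta_i^2,\qquad\zeta_i:=\frac{c_i}{r_i}-\frac{c_1(\CF)}{\rk\,\CF}.
\end{equation}
By the Hodge index theorem, $\zeta_i^2\leq0$ if $\zeta_i\cdot H_\lambda=0$, and $\zeta_i^2$ is bounded above if $|\zeta_i\cdot H|$ is bounded. Moreover $\td$ is subadditive in filtrations. In both cases, if (a) is known for the factors and these have rank $\leq r'$, we obtain a lower bound for $\Delta(\CF)$ and the inequality in (b).

We argue by induction on the rank. The preceding remark gives (a) and (b) for strictly semistable $\CF$. For $H$-semistable $\CF$, part (a) follows from (L) and Lemma \ref{lemdim}.

The numbers $\xi(\CG)\cdot C_i$ lie in a discrete set and are bounded above as $\CG$ varies. So $\lambda\mapsto\max_\CG\xi(\CG)\cdot H_\lambda$ is the maximum of finitely many rational affine functions. Hence, if $\CF$ is $\lambda$-semistable but not $H$-semistable, it is strictly semistable for some $\lambda'$. This completes (a) and (b), and proves (c) in that case.

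If $\CF$ is $H$-semistable and $\CG$ is saturated with $\xi(\CG)\cdot H\geq-a$, the Harder-Narasimhan factors of $\CG$ and $\CF/\CG$ have bounded $|\zeta_i\cdot H|$. This proves (c).

In (d), formula \eqref{eqD} bounds $-\xi^2$, and the Hodge index theorem gives $-\xi^2\geq2|\xi\cdot C_0||\xi\cdot C_1|/(C_0\cdot C_1)$. So $(\xi\cdot C_0,\xi\cdot C_1)$ takes finitely many values. \qed

\medskip
The argument also shows that for $\lambda$ close to $i\in\{0,1\}$, the space $M^\circ$ consists exactly of the $i$-stable sheaves with the given invariants.

\section{The linear form $\CJ$}\label{sJ}

We recall the properties of $P_*$ which follow from the theory of weights and from cohomological descent (see \cite[\S\S6, 7]{Ja}). For $Y$ smooth and proper, $P_*(Y)$ is the whole homology. For $Z\subseteq Y$ closed, and for proper surjections $Y_0\to Y$ and $Y_1\to Y_0\times_YY_0$, the sequences
$$P_*(Z)\to P_*(Y)\to P_*(Y\setminus Z)\to0,\qquad P_*(Y_1)\to P_*(Y_0)\to P_*(Y)\to0$$
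are exact. All the cohomology classes used below are polynomials in K\"unneth components of algebraic classes. They therefore extend from $W^\circ$ to $W$, and they preserve $P_*$.

\medskip
{\it Proof of Lemma \ref{lemJ}.} Two extensions of $\ch_2(\CF)$ to $X\times W$ differ by images of divisors on varieties $X\times W_1$, with $W_1$ smooth of dimension $\dim W-1$. Such a divisor acts on $H^2(X)$ by pairing with an algebraic class, so it kills $x$. Thus $\mu_W$ is well defined. Since $x$ restricts to zero on curves, $\mu_W$ is also unchanged if $\CF$ is modified along a curve defined over $k$.

The formation of $\mu_W$ commutes with pull-back of flat families. More generally, since $\ch_2$ commutes with specialisation, its restriction to an alteration of a prime divisor is computed by any flat limit of $\CF$ along that divisor. If $\td(\CF)<n$, then after an alteration $\mu_W$ comes from a variety of dimension $<n$, so $\mu_W^n=0$.

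Call an open subset $W^1\subseteq W$ {\it full} if $\mu_W^n$ vanishes on every smooth projective variety mapping to $W\setminus W^1$. If $W^\circ\to Y$ is proper, then $W^\circ$ is full. Indeed we may suppose that the complement is a divisor. The valuation of a component has no centre on $Y$, so it has a negligible limit. By the first exact sequence, $\int\mu_W^n$ thus factors through $P_n(W^\circ)$.

These forms are compatible with proper morphisms over $Y$. Taking for $Y_0$ and $Y_1$ disjoint unions of such varieties $W^\circ$, we obtain $\CJ$ from the second exact sequence. The remaining assertions follow from the defining formula. \qed

\medskip
The first exact sequence gives one more rule. If a class $\zeta$ on $Y$ agrees with $\tilde\zeta\in H^*(W)$ on a full open subset of $W^\circ$, then
\begin{equation}\label{eqfull}
\CJ\big(\zeta\cap f_*(\gamma|_{W^\circ})\big)=\int_\gamma\tilde\zeta\,\mu_W^n.
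\end{equation}

\begin{lemma}\label{lemiso}
Let $\CF,\CF'$ be flat families of modules over a variety $T\to B$. Suppose that at each geometric point, every non-zero homomorphism from $\CF$ to $\CF'$ is injective. Let $\phi:\CF\to\CF'$ be an injection over the generic point, with cokernel supported on a closed set $Z$. After a modification of $T$ and a twist by a line bundle on $T$, it extends to a homomorphism which is an isomorphism outside the closure of $Z$.
\end{lemma}

\begin{proof}
The functor of homomorphisms is represented by a linear scheme over $T$. Replace $T$ by the closure of $\phi$ in its projectivisation. The universal homomorphism is injective on all fibres, so its cokernel is flat over $T$. Its support is therefore the closure of its generic support.
\end{proof}

\section{Proofs of the statements of subsection \ref{ssC}}\label{sC}

\subsection{The boundary}

{\it Proof of Proposition \ref{propbd}.} For a finite set $\Sigma\subseteq X(k)$, let $\CF_\Sigma$ be the module which equals $\CF^{\vee\vee}$ near $\Sigma$ and $\CF$ elsewhere. We have
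$$\Delta(\CF_\Sigma)=\Delta-\frac{2r}R\,{\rm length}(\CF_\Sigma/\CF).$$
The length at a point $y$ is that of $\CE xt^1_\CO(\CF,\CO)_y$, so it can only increase under specialisation.

{\it First step.} Let $\gamma$ be supported on an irreducible closed $Y\subseteq M^\partial$. Let $b$ be a geometric generic point of the image of $Y$ in $B$, and put $m:=r/i_b\geq4$. Choose $y\in X(k)$, not used before, near which $\CA_b$ is Azumaya over a smooth surface radicial over $X$. The fibre of $\CA_b$ at $y$ is then an algebra of matrices of size $R/i_b$ over a commutative local algebra. This description spreads out over a finite flat cover of a dense open subset $V$ of the image of $Y$.

Consider the open part of $Y$ which lies over $V$ and on which $\CF$ is locally free at $y$. There $\CF$ is projective over $\CA$ near $y$, since the centre is regular. On the cover, $\CF|_y$ thus has a filtration whose quotients are all isomorphic to a single vector bundle of rank $m$. Hence $\omega_m$ vanishes on this open part.

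It follows that $\omega_m\cap\gamma$ is a sum of classes supported on irreducible closed sets of two kinds. On those of the first kind, the image in $B$ has smaller dimension. On those of the second kind, every module has length $\geq R/i_b$ at $y$, so that adding $y$ to $\Sigma$ lowers the discriminant by at least $2m$.

We repeat this $N$ times, using one factor of each copy of $\omega$. The first kind occurs at most $\dim B$ times, and $2m\geq\deg\omega_m+1$. So $z\cap\gamma$ is a sum of classes $z'\cap\gamma'$ with the following property. There are a set $\Sigma$ and a number $e\geq0$ such that $\Delta(\CF_\Sigma)\leq\Delta-e$ on the support of $\gamma'$, and $z'$ is a product of classes $u_2,u_3,\omega_m$ with
\begin{equation}\label{eqz'}
\deg z'\geq\deg z-e+N-O(1).
\end{equation}

{\it Second step.} We may suppose that $\gamma'$ comes from a class on $W$, where $W^\circ$ is proper over the support of $\gamma'$ and carries a family $\CF$. Apply Lemma \ref{lemdim} with $\epsilon$ small compared to $\eta$, and take a margin $a$ which is large compared to the resulting constant $c$. The locus $W^1\subseteq W^\circ$ where $\CF$ is $H$-stable with margin $a$ is a full open subset. We may suppose that it is not empty.

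The lemma, applied to the generic $\CF_\Sigma$, gives a module $\CF'\supseteq\CF$, equal to $\CF$ outside $\Sigma$ and a curve $D$ of bounded degree. After an alteration, both $\CF'$ and $\mu_W$ come from a smooth projective variety $W'$ through a dominant morphism $W\to W'$ over $B$, with
\begin{equation}\label{eqW'}
\dim W'\leq\Delta-e+N/4.
\end{equation}
The degree of $\CF'$ exceeds that of $\CF$ by at most $c$. So $\CF'$ is $H$-stable, and it has an $H$-stable limit along every discrete valuation centred on $W^1$: take the limit which agrees with $\CF$ at the generic point of the special fibre. We choose $W'$ with an open subset which is proper over the moduli space of $H$-stable modules and carries a family $\CF'$. Then $W^1$ maps into this open subset.

By the choice of the margin, Lemma \ref{lemiso} applies over $W^1$. After an alteration and a twist, $\CF$ and $\CF'$ are thus isomorphic over $W^1$ outside $\Sigma$ and a family of curves $D_v$ ($v\in W^1$) of bounded degree.

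Write $z'=\prod z_i$, with factors $u_2,u_3,\omega_m$. Choose general points $y_i\in X(k)\setminus\Sigma$, so that no $D_v$ contains $c_0$ of them, where $c_0=O(1)$. The class $z_i(\CF)-z_i(\CF')$ vanishes on the open set where $y_i\notin D_v$. Any $c_0$ of these open sets cover $W^1$, so any product of $c_0$ of these differences vanishes on $W^1$.

On $W^1$, the class $z'$ is therefore a sum of products in which all but $O(1)$ of the factors come from $H^*(W')$. The part of such a product which comes from $W'$, multiplied by $\mu_W^n$, has degree at least
$$d-e+N-O(1)\geq\Delta-e+N/2-O(1),$$
by \eqref{eqz'}. This exceeds $\dim W'$ by \eqref{eqW'}. We conclude by \eqref{eqfull}. \qed

\subsection{The recurrence}

{\it Proof of Proposition \ref{proprec}.} Since $u$ has level $0$, it suffices to find one polynomial for each fibration and to multiply the two. We treat $C:=C_0$.

Let $\Coh$ be the smooth stack of coherent sheaves of rank $r$ and degree $1$ on $C$. Its cohomology is finite dimensional in each degree and is generated by K\"unneth components of Chern classes \cite{He}; in particular it is pure. For $0\leq a<r$, let $M^\circ_a$ denote any of the moduli spaces of $0$-stable twisted sheaves of rank $r$ and determinant $\CD(-aC)$ over $B^\circ$. As $\alpha$ is trivial on $C\times U$, restriction to $C$ gives a morphism $M^\circ_a\to\Coh$. For $\phi\in H^*(\Coh)$ and $\tau\in\mD$, of total degree $\leq N/4$, put
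$$\langle\phi\otimes\tau\rangle_a:={\mathcal I}(\phi\tau\cap[M^\circ_a]),$$
the discriminant being chosen so that the dimension is $d$.

Let $d_0$ be the dimension of the stable locus of $\Coh$, and suppose that $\deg\phi>d_0$. Then $\phi$ is supported on the unstable locus. By purity it is a finite sum of classes $\pi_*\psi$. Here $\pi:\Fl\to\Coh$ is the projective morphism from the smooth stack of exact sequences
$$0\to S_1\to\bullet\to S_2\to0$$
of a given numerical type, with $r_2:=\rk\,S_2>0$ and $r\deg S_2<r_2$. (In a given degree, this can be checked on an open substack of finite type.) Let $\pi':\Fl'\to\Coh$ be the analogous morphism with $S_1$ and $S_2$ interchanged. Both $\Fl$ and $\Fl'$ are vector bundle stacks over the stack of pairs $(S_1,S_2)$, so their cohomology rings are identified.

Given $E$ with a quotient $E|_C\to S_2$, put $E':=\ker(E\to S_2)$. Since $\CO_C(C)$ is trivial, there is an exact sequence $0\to S_2\to E'|_C\to S_1\to0$, and $E=\ker(E'\to S_1)(C)$. The sheaf $E'$ is again $0$-stable, and
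$$\det E'=(\det E)(-r_2C),\qquad\Delta(E')=\Delta(E)+2(r\deg S_2-r_2)<\Delta(E).$$
These two modifications make sense for families over derived schemes and are mutually inverse. The formula for the determinant holds in such families, since it is pulled back from the smooth stack of the sheaves $S_2$. So we have an equivalence of derived fibre products
$$\CH:=M^\circ_a\times_\Coh\Fl\ \simeq\ M^\circ_{a'}\times_\Coh\Fl',$$
where $a'\equiv a+r_2\pmod r$, and where $E'$ is replaced by $E'(C)$ if $a+r_2\geq r$.

We claim that the two projections of $\CH$, composed with $\mathcal I$, give the same linear form on $P_d(\CH)$. Represent a class by means of a proper morphism $W^\circ\to\CH$. After an alteration, each of the two families extends to an open subset of $W$ which is proper over the corresponding moduli space over $B$. The two families define the same class $\mu_W$, because they differ only along $C$. The open subset where both are defined and $0$-stable is full. On this subset, Lemma \ref{lemiso} shows that they define the same class $z$, after a further alteration. The claim follows from \eqref{eqfull}.

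On $\CH$, a descendent of $E$ is the sum of the same descendent of $E'$ and of a class from $\Fl'$. The latter is zero for descendents of level $0$. Twisting by $\CO(C)$ changes a descendent by one of lower level. The projection formula, applied to both sides of $\CH$, now gives
\begin{equation}\label{eqred}
\langle\pi_*\psi\otimes\tau\rangle_a=\langle\pi'_*\psi\otimes\tau\rangle_{a'}+\sum_i\langle\phi_i\otimes\tau_i\rangle_{a'},
\end{equation}
where the $\tau_i$ have lower level than $\tau$. The tensor on the right has smaller total degree than the one on the left, because the discriminant has dropped. It depends $\mQ_\ell[u]$-linearly on $\tau$, and it does not depend on $n$ or $z$.

Let $V$ be the sum, over $0\leq a<r$, of copies of the part of degree $\leq d_0$ of $H^*(\Coh)$. The class $u$ comes from $\Coh$. Multiply the first factor of a tensor by this class, and then apply \eqref{eqred} repeatedly, using fixed decompositions of the elements of a basis of $H^*(\Coh)$. This defines a $\mQ_\ell[u]$-linear endomorphism $T$ of $V\otimes\mD$ which raises the total degree by at most $2$ and satisfies
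$$\langle(1\otimes u)v\rangle=\langle Tv\rangle.$$
Moreover $T\equiv T_0\otimes1$ modulo terms of lower level, for some endomorphism $T_0$ of the finite dimensional space $V$. If $Q$ is the characteristic polynomial of $T_0$, then $Q(T)$ lowers the level. So $Q(T)^{l+1}(1\otimes\tau)=0$, as required. \qed

\subsection{Crossing a wall}

{\it Proof of Proposition \ref{propwall}.} It suffices to compute the jump at one wall $\lambda$. Among the $\lambda$-semistable modules with our invariants, let $\mathfrak N$ be the open substack of those which are stable or have exactly two Jordan-H\"older factors, of ranks $1$ and $s$. The other ones are negligible. The strictly semistable points of $\mathfrak N$ lie over finitely many points of $U$.

Let $M^\pm\subseteq\mathfrak N$ be the loci which are stable just above and just below $\lambda$. A point lies outside $M^-$ (resp. $M^+$) if and only if it has a saturated submodule of the same slope with $\xi(\CG)\cdot C_0>0$ (resp. $<0$). Since the two factors are stable of different ranks, the only points with non-trivial stabiliser are the direct sums, and their stabiliser is $\mG_m$.

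Over $B^\circ$ consider the line bundle
$$\CL:=\det R\Gamma(C_0,E)^{r}\otimes\det(E|_y)^{-\chi(E|_{C_0})}.$$
At a direct sum it has weight $\pm\xi\cdot C_0$, which is prime to $p$. Extend $\CL$ to a coherent sheaf on $\mathfrak N$ and form the projectivisation of $\CO\oplus\CL$. Over $B^\circ$, a point of it is a pair $(E,\zeta)$ with $\zeta\in\CL\cup\{\infty\}$. Remove the points with $\zeta=0$, $E\notin M^-$ and those with $\zeta=\infty$, $E\notin M^+$. We obtain a Deligne-Mumford stack $\mM$, on which $\mG_m$ acts by scaling $\zeta$.

{\it The stack $\mM$ is separated and almost proper.} Consider a point over the fraction field of a discrete valuation ring. If $\zeta\in\{0,\infty\}$, or if the centre is in $B\setminus B^\circ$, we conclude by Langton's theorem and the uniqueness of stable limits. Otherwise choose a $\lambda$-semistable model $\CF$. We may suppose that its special fibre is in $\mathfrak N$. The model gives a valuation $v(\zeta)$. An elementary modification along a saturated submodule $\CG$ of the same slope preserves $\mathfrak N$ and changes $v(\zeta)$ by $\pm\xi(\CG)\cdot C_0$, with a universal sign. Replacing $\CL$ by its inverse from the start if necessary, we may suppose that the sign is minus.

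After a ramified extension, $|\xi\cdot C_0|$ divides $v(\zeta)$. If $v(\zeta)>0$ and the special fibre is not in $M^-$, a modification lowers $v(\zeta)$ by $|\xi\cdot C_0|$. So we eventually reach $v(\zeta)=0$ or $M^-$. The case $v(\zeta)<0$ is symmetric. Thus a limit exists.

For uniqueness, let $\pi$ be a uniformiser and let $\CF'\subsetneq\CF$ be two limits, with $\CF'\not\subseteq\pi\CF$. At the generic point of the special fibre, consider the lattices $\CF'+\pi^i\CF$. Each is obtained from the previous one by a modification along the image of the special fibre of $\CF'$. The kernels of these maps are nested, of the same slope, and hence equal as long as they are non-zero. So all the modifications have the same $\xi$, say with $\xi\cdot C_0>0$, and $v'(\zeta)<v(\zeta)$. But the special fibre of $\CF$ is not in $M^-$, so $v(\zeta)\leq0$, and that of $\CF'$ is not in $M^+$, so $v'(\zeta)\geq0$. This is a contradiction.

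{\it Localisation.} Let $\hbar$ be the equivariant parameter. The stacks $\mM_i:=(\mM\times({\mathbb A}^{i+1}\setminus0))/\mG_m$ are also almost proper. For an equivariant class $\gamma$ of lowest weight and dimension $n-i$, put $\CJ^{\mG_m}(\gamma):=\hbar^i\CJ(\gamma|_{\mM_i})$ if $i\geq0$, and $\CJ^{\mG_m}(\gamma):=0$ otherwise. This form is $\mQ_\ell[\hbar]$-linear.

The part $\mM^\circ$ over $B^\circ$ is quasi-smooth of virtual dimension $\vd(M^\circ)+1$. Extend $\tau\cap[\mM^\circ]$ to an equivariant class $\gamma$ on $\mM$. Then $z\cap\gamma$ has dimension $n+1$, so $\CJ^{\mG_m}(z\cap\gamma)=0$.

The virtual localisation formula, which holds for quasi-smooth Deligne-Mumford stacks over any field \cite{AKLPR}, says that $[\mM^\circ]=\sum_F[F]/e(N_F^{\rm vir})$ after inverting $\hbar$. The fixed loci $F$ are the parts of $M^+$ and $M^-$ over $B^\circ$, and finite gerbes over the spaces $F_w\times_UB^\circ$ with $\lambda(\xi)=\lambda$ and $\Delta(w)=\Delta$.

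Cap this formula with $\tau$ and extend its terms to $\mM$. The result differs from $\gamma$ by a class supported over $B\setminus B^\circ$. After inverting $\hbar$, that class comes from the fixed locus over $B\setminus B^\circ$, where $z$ does not involve $\hbar$. So it contributes nothing, by Proposition \ref{propbd}.

The loci $M^\pm$ contribute the two values of $\Phi$, divided by $\hbar$, with opposite signs. Over $F_w$, let $t$ be the difference between the equivariant first Chern classes per unit of rank of the two summands $E_1,E_2$ at $y$. Then \eqref{eqch} holds. Since $c_1(\CL)=\pm\hbar$ there, $\hbar$ is a non-zero multiple of $t$ plus a tautological class. The virtual normal bundle is
$$R\Hom(E_1,E_2)[1]\oplus R\Hom(E_2,E_1)[1].$$
By Grothendieck-Riemann-Roch, its inverse Euler class has the shape stated for $\nu_w$. Pushing forward from $B^\circ$ to $U$ multiplies by the degree of the alteration. Taking residues gives the formula. \qed

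\subsection{Existence of active walls}

{\it Proof of Proposition \ref{propact}.} Take $\xi:=se_0-e_1$ and $j=0$. Then ${\bf P}_\xi$ contains the line bundle $\CO(e_0)$ over $0\in U$, and $\xi\cdot H=s-1$ is prime to $s$. The class $-\int_X\theta^2H$, where $\theta$ is the $H^1\otimes H^1$ component of $c_1(L)$, is tautological and is ample on ${\bf P}_\xi$. By \eqref{eqP}, its $g$-th power cuts $[F_w]$ down to a combination $\sum c_i[M_i]$ with all $c_i>0$. Here $M_i$ is a moduli space of untwisted sheaves $G$ of rank $s$ with a fixed determinant $\CD_i$ of class $-\xi$. Up to negligible sets, we may take $M_i$ to consist of the $G$ which are $H$-stable with a large fixed margin. On $M_i$ the class $\mu$ is $\mu(G):=\ch_2(G)(x)$.

Fix a large multiple $\beta$ of $sH$, and smooth curves $\Gamma_i$ in the linear systems of $\CO(\beta-\xi)\otimes\CD_i^{-1}$. They all have numerical class $\beta$.

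{\it A family on which $\mu$ has a high non-zero power.} For large $m$ put $\Lambda:=\CO(\beta-\xi+smH)$ and $l:=h^0(K_X\otimes\Lambda(\Gamma_i))$, which is independent of $i$. Let $Z$ be the generic set of $l$ points. Then $H^0(I_Z\otimes K_X\otimes\Lambda(\Gamma_i))=0$. By duality, the restriction
$$\Ext^1(I_Z\otimes\Lambda,\CO)\to H^1(\Gamma_i,\Lambda^{-1})$$
is surjective. Define $F$ over $k(X^l)$ by a general extension
$$0\to\CO^{s-1}\to F(mH)\to I_Z\otimes\Lambda\to0.$$
A globally generated bundle on a curve is an extension of its determinant by a trivial bundle. Hence $F|_{\Gamma_i}$ is a general bundle with its determinant. In particular it is stable, so $F$ is $H$-stable. By Riemann-Roch,
$$\Delta(F)=2sl-(s-1)\Lambda^2=2l+O(\sqrt l).$$
The degree of $F$ is prime to $s$, so its moduli space is projective and fine. Thus $F$ extends to a family of $H$-stable sheaves over a smooth projective alteration $W$ of $X^l$. We have
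$$\int_W\mu(F)^{2l}=\deg(W/X^l)\,(2l)!\,2^{-l}(x^2)^l\neq0.$$
In particular the generic $F$ has $\td(F)\geq2l$. By Proposition \ref{propM} (c), it is $H$-stable with any prescribed margin when $l$ is large.

Given a small $\epsilon>0$ and a large $n$, we choose $m$ so that $2l=n+j_0$ with $\epsilon n\leq j_0\leq2\epsilon n$.

{\it A correspondence between $W$ and $M_i$.} Choose $\Delta'$ so that $\chi(F)-\chi(G)$ is the least Euler characteristic of a line bundle quotient of one of the generic bundles $F|_{\Gamma_i}$. Then $\Delta'=\Delta(F)+O(1)$.

As $\beta$ is large, stability gives $\Ext^2(G,F)=0$ on $W\times M_i$. So the space $Y_i\to W\times M_i$ of lines in $\Hom(G,F)$ is projective and quasi-smooth. The powers of $c_1(\CO_{Y_i}(1))$ push forward to Chern classes of $-R\Hom(G,F)$. Let $\vartheta$ be a polynomial in this class, in classes from $W$ and in descendents of $G$. By Riemann-Roch and K\"unneth, $\vartheta\cap[Y_i]$ pushes forward to $\sigma\cap[M_i]$, where $\sigma$ is tautological and does not depend on $i$. So it suffices to find $\vartheta$ with $\sum c_i\,\CJ(\vartheta\cap[Y_i])\neq0$.

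Because of the margin, all the maps $G\to F$ are injective. Their determinants define a morphism $Y_i\to|\Gamma_i|$. Over the generic point of $W$, its fibre above $\Gamma_i$ is, as a set, the projective scheme of line bundle quotients of $F|_{\Gamma_i}$ with the chosen Euler characteristic. Indeed, minimality prevents $F/G$ from having zero-dimensional torsion, and every kernel has the required margin.

Since $F|_{\Gamma_i}$ is general, this scheme is empty or of the expected dimension $e=\chi_{\Gamma_i}(S_1,S_2)$, where $S_2$ is the quotient and $S_1$ the kernel. This is also its virtual dimension, which is
$$\chi(G,F/G)+\chi(\CO_X)-\chi(\CO_X(\Gamma_i))=\chi_{\Gamma_i}(S_1,S_2).$$
Let $\vartheta_1$ be the top power of the hyperplane class of $|\Gamma_i|$, multiplied by the $e$-th power of $c_1(\det R\Gamma((F/G)(aH)))$ for large $a$. It is a class of the allowed kind. The class $\vartheta_1\cap[Y_i]$ is represented by a cycle of dimension $2l$ supported above the point $\Gamma_i$. Its degree $d_i$ over $W$ is $\geq0$, and $d_i>0$ for at least one $i$.

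Now put
$$\vartheta_2:=\sum_{a\leq j_0}\binom{2l}a\mu(G)^{j_0-a}\big(\mu(F)-\mu(G)\big)^a.$$
Let $Y$ be a component of the above cycle. Let $j_1$ be the generic length on $Y$ of the zero-dimensional torsion of $F/G$. The rest of $F/G$ is supported on the fixed curve $\Gamma_i$.

If $2j_1\leq j_0$, then $(\mu(F)-\mu(G))^a=0$ for $a>j_0$ on a smooth projective alteration $\tilde Y$ of a compactification of $Y$. By \eqref{eqfull},
$$\CJ(\vartheta_2\cap[Y])=\int_{\tilde Y}\mu(F)^{2l}=\deg(Y/W)\int_W\mu(F)^{2l}.$$
If $2j_1>j_0$, the preimage in $F$ of the torsion is a stable sheaf of discriminant $\Delta'-2sj_1$. By Proposition \ref{propM} (a), and since $s\geq3$,
$$\td(G)\leq2l-(2s-2)j_1+o(n)<n.$$
So $\CJ(\vartheta_2\cap[Y])=0$. Such a $Y$ does not dominate $W$, so the previous formula holds in this case as well. Altogether
$$\sum c_i\,\CJ(\vartheta_1\vartheta_2\cap[Y_i])=\Big(\sum c_id_i\Big)\int_W\mu(F)^{2l}\neq0.$$
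Thus $w=(\xi,0,\Delta')$ is active, and $\Delta(w)\leq\frac rs(1+2\epsilon)n+O(\sqrt n)$. \qed

\section{Proof of Theorem \ref{THA}}\label{sTHA}

We keep the assumption that $\rho(X)<b_2(X)$, and we derive a contradiction.

For $n\geq n_0$, let $\Delta_n$ be the least value of $\Delta(w)$ among the $w$ which are active for $n$. Let $\Xi_n$ be the set of active $w$ attaining it. An active $w$ has $\vd(F_w)\geq n$, and the formulas of subsection \ref{ssC} give
$$\Delta(w)\geq\frac rs\,\vd(F_w)+\Big(2r-\frac{2r}s\Big)j-O(1).$$
Together with Proposition \ref{propact}, this shows that $\Delta_n=\frac rsn+o(n)$, that $j=o(n)$ on $\Xi_n$, and that
$$\delta:=1+\max_{w\in\Xi_n}(\vd(F_w)-n)=o(n).$$
Since $\Delta_n-rn\to-\infty$, there are arbitrarily large $n$ such that
\begin{equation}\label{eqrec}
\Delta_n-rn<\Delta_{n'}-rn'\qquad\text{for all }n_0\leq n'<n.
\end{equation}
We consider only such $n$.

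\begin{lemma}\label{lemmin}
If $w=(\xi,j,\Delta')\in\Xi_n$, then $j=0$ and $\xi$ lies in a finite set independent of $n$.
\end{lemma}

\begin{proof}
We have $F_w=X^{[j]}\times F_{w'}$ with $w'=(\xi,0,\Delta')$, and $\mu$ is the sum of the classes of the two factors. The discriminant $\Delta(w')=\Delta_n-2rj$ is admissible for all $n'\in[n-2j,n]$. By the binomial formula, $w'$ is active for one of these $n'$. If $j>0$, then $n'<n$ by minimality and $\Delta_{n'}-rn'\leq\Delta_n-rn$. This contradicts \eqref{eqrec}.

Let $L_1$ be a line bundle on $X$. The substitution $(L,G)\mapsto(L\otimes L_1^s,G\otimes L_1^{-r})$ replaces $\xi$ by $\xi':=\xi+rs\,c_1(L_1)$. Suppose that $\xi'$ defines a wall datum and that $-\xi'^2<-\xi^2$. The substitution identifies the two moduli spaces, their virtual classes and their tautological rings, outside negligible sets. So the new datum is active, contradicting minimality. Hence $-\xi^2$ is minimal among the classes of wall data congruent to $\xi$ modulo $rs$, and it is therefore bounded. By the Hodge index theorem, only finitely many $\xi$ with $(\xi\cdot C_0)(\xi\cdot C_1)<0$ have $-\xi^2$ bounded.
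\end{proof}

In particular, an element of $\Xi_n$ is determined by its class $\xi$. Let $T_w$ be the tautological ring of $F_w$ modulo the classes of degree $>\delta$, and put $T:=\prod_{w\in\Xi_n}T_w$. Let $T^+$ be the ideal of elements of positive degree. The rule \eqref{eqch} gives a graded homomorphism $\mD\to T[t]$. Modulo $T^+$, the Chern roots at a point are $st/r$, once, and $-t/r$, $s$ times. Hence
\begin{equation}\label{eqlead}
u_2\equiv\frac s{2r}\,t^2,\qquad u_3\equiv\frac{s(s-1)}{6r^2}\,t^3,\qquad\omega_m\equiv\binom{m/r}{m+1}t^{m+1}.
\end{equation}
For the last formula we used that $c_{m+1}$ of a class of rank $m$ is invariant under twisting. All three coefficients are non-zero, since $0<m<r$.

\begin{lemma}\label{lemsep}
For every homogeneous $\sigma\in T$ there is a homogeneous $\tau\in\mD$ of degree $O(\delta)$ whose image in $T[t]$ is $v\sigma$, where $v$ is congruent modulo $T^+$ to a non-zero monomial in $t$.
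\end{lemma}

\begin{proof}
We first consider the image $A$ of $\mD[t]$ in $T[t]$. Write $\ch(L)=e^{c+\theta}$, where $c=(c_1(\CD)+\xi)/r$ and $\theta\in H^1(X)\otimes H^1(F_w)$. Let $\theta_1,\dots,\theta_{2g}$ be the components of $\theta$. By \eqref{eqch}, the ring $A$ contains the K\"unneth components of
\begin{equation}\label{eqsep}
e^{t/r}\ch(E)=e^{t+c+\theta}+\ch(L\otimes G).
\end{equation}
In the part of degree $i=\delta+3$, the second term has zero components in $T$. So $A$ contains the components of $(t+c+\theta)^i$. Pairing with $H^3(X)$, we find that $t^{i-1}\theta_a\in A$. Pairing with $\gamma\in H^2(X)$, multiplying by $t^i$ and subtracting the terms quadratic in $\theta$, we find that $t^{2i-1}(c\cdot\gamma)\in A$.

The classes $c$ separate the boundedly many elements of $\Xi_n$, and the $\theta_a$ anticommute. Let $T_0\subseteq T$ be the subalgebra generated by the idempotents and the $\theta_a$. By interpolation, $t^{i_0}T_0\subseteq A$ for some $i_0=O(\delta)$. By \eqref{eqsep}, the rings $A$ and $T_0$ together generate $T[t]$. Hence $t^{i_0}T[t]\subseteq A$. So there is $f\in\mD[h]$, homogeneous of degree $O(\delta)$ with $\deg h=1$, such that $f(st/r)=t^{i_0}\sigma$.

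It remains to eliminate $h$. Let $\Tr:\mD[h]\to\mD$ be the $\mD$-linear map with $\Tr(h^i)=i!\,\ch_i(\pt)$, where $\ch_0(\pt)=r$ and $\ch_1(\pt)=0$. In $T[t]$ we have, for any $f_1\in\mD[h]$,
$$\Tr(f_1)=f_1(st/r)+\sum_{a\geq0}f_1^{(a)}(-t/r)\,\ch_a(G)(\pt).$$
Put $\kappa(h):=(s-1)\ch_2(\pt)\,h+3\ch_3(\pt)$. By \eqref{eqlead}, the coefficients of $\kappa(-t/r)$ have degree $\geq1$ in $T$, while $\kappa(st/r)$ is congruent to a non-zero multiple of $t^3$. For $f_1=\kappa^{\delta+1}f$, each term of the sum therefore has coefficients of degree $>\delta$, and vanishes. We take $\tau:=\Tr(\kappa^{\delta+1}f)$.
\end{proof}

We can now conclude. Choose $w_0\in\Xi_n$ and a homogeneous tautological class $\sigma$ with $\CJ(\sigma\cap[F_{w_0}])\neq0$. Its degree is $\vd(F_{w_0})-n$. View it as an element of $T$ whose other components are zero, and let $\tau$ be given by Lemma \ref{lemsep}. Its level is at most some $l=O(\delta)$. Put
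$$\tau':=Q(u)^{l+1}\tau.$$
This element has degree $O(\delta)=o(n)$, and its term of top degree is $u^a\tau$ for some $a$.

Choose $z$ as in \eqref{eqz} so that the discriminant associated with $u^a\tau$ is $\Delta_n$. This prescribes $\deg z=n/s+o(n)$, which can be achieved because $N\deg\omega<n/2s$. By Proposition \ref{proprec},
$$\Phi^0(\tau')-\Phi^1(\tau')=0.$$

We compute the same quantity by Proposition \ref{propwall}. The lower terms of $\tau'$ involve only wall data with $\Delta(w)<\Delta_n$. These are not active, so they contribute nothing. For the term $u^a\tau$, only the elements of $\Xi_n$ can contribute, and by the choice of $\tau$ only $w_0$ does. A multiple of $\sigma$ by a class of positive degree pairs to zero, for reasons of dimension. So we may reduce $z$, $u$, $v$ and $\nu_{w_0}$ modulo $T^+$. By \eqref{eqlead}, each becomes a non-zero monomial in $t$, and by homogeneity the total exponent is $-1$. The residue is therefore a non-zero multiple of $\CJ(\sigma\cap[F_{w_0}])$. This contradiction proves that $\rho(X)=b_2(X)$. \qed

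\section{Proof of Theorem \ref{THB}}\label{sTHB}

Proof of (a): Frobenius has the same characteristic polynomial on $\ell$-adic and on crystalline cohomology \cite{KM}, so $X_{0,\bar\mF_q}$ is supersingular. By Theorem \ref{THA}, divisor classes span $H^2(X_{0,\bar\mF_q},\mQ_\ell(1))$. Taking Galois invariants gives the Tate conjecture. For a surface over a finite field, this conjecture implies the finiteness of the Brauer group and the Artin-Tate formula \cite{T1,Mi}.

Proof of (b): let $X_0\to S$ be a regular projective model of the curve. The zeros of $L(J,s)$ correspond to the eigenvalues of Frobenius on $H^1(S_{\bar\mF_q},\iota_*V)$, where $V$ is the first cohomology group of the generic fibre and $\iota$ is the inclusion of the generic point. By the Leray spectral sequence, the remaining eigenvalues on $H^2(X_{0,\bar\mF_q})$ come from a multisection and from components of fibres, so they are $q$ times roots of unity. Thus (a) applies to $X_0$. The Tate conjecture for $X_0$ is equivalent to the equality of the rank of $J(K)$ with ${\rm ord}_{s=1}L(J,s)$ (see \cite{T1} and \cite[\S6]{U}). By \cite{KT}, this equality implies the finiteness of the Tate-Shafarevich group and the formula for the leading coefficient. \qed

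\appendix

\section{Orders with simple reduction}

In this appendix $X$ is any smooth projective surface over $k$, with an effective ample divisor $H$.

Let $\Omega\supseteq k$ be algebraically closed and let $O\supseteq k$ be a valuation ring of $\Omega$, with residue field $\kappa$. Let $O(X)$ be the local ring of $X_O$ at the generic point of the closed fibre. It is a valuation ring of $\Omega(X)$, with residue field $\kappa(X)$ and with the same value group as $O$.

Let $A$ be a finite dimensional simple $\Omega(X)$-algebra with purely inseparable centre. A {\it good order} is a subring $A^+$ which is the $O(X)$-span of a basis of $A$ and whose reduction is semisimple. The reduction is then simple, with purely inseparable centre. Indeed, over the strict henselisation of $O(X)$, a central idempotent of the reduction lifts to an idempotent, which is central by Nakayama's lemma, whereas $A$ remains simple.

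The next lemma is a non-commutative analogue of the finiteness theorem of Grauert and Remmert.

\begin{lemma}\label{lemloc}
If $O$ has finite rank, then $A$ has a good order.
\end{lemma}

\begin{proof}
If $O$ is a composite of two valuations, we choose a good order for the coarser one and take the preimage of a good order in its reduction. So we may suppose that $O$ has rank one. That a given basis spans a good order is a first order condition on finitely many coefficients in $\Omega$. By the model completeness of algebraically closed valued fields \cite{Ro}, we may thus enlarge $\Omega$ and suppose that it is spherically complete.

Over the completion of its centre, $A$ becomes a matrix algebra over a division algebra, to which the absolute value extends. The maximum of the absolute values of the entries is a submultiplicative norm on $A$, with values in $|\Omega|$. Let $A^+$ be its unit ball. By density, the reduction $\bar A$ is a matrix algebra over the residue division algebra. Lifts of a $\kappa(X)$-basis of $\bar A$ are orthonormal. So it suffices to prove that $\dim\bar A\geq\dim A$.

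Choose a coherent order $\CA\subseteq A$ on $X_\Omega$ and put $S_i:=H^0(\CA(iH))\subseteq A$. By spherical completeness, $S_i$ has an orthonormal basis over $\Omega$. So its reduction $\bar S_i\subseteq\bar A$ has the same dimension, which is asymptotic to $\dim A\cdot H^2i^2/2$.

Reducing characteristic polynomials, we see that the homogeneous elements of the graded ring $\bar S:=\bigoplus\bar S_i$ are integral over $\bigoplus H^0(X_\kappa,iH)$. Their reduced traces thus lie in the integral closure of this ring in the centre, which is a finite module. The reduced trace form is non-degenerate and the $\bar S_i$ span $\bar A$. Hence $\bar S$ is a finite graded module, of rank at most $\dim\bar A$. Comparing Hilbert functions gives the inequality.
\end{proof}

\begin{lemma}\label{lemglob}
Let $U$ be a quasi-projective variety and let $\CA^\circ$ be an Azumaya algebra on $X\times U$. There are a smooth projective variety $B$, an alteration $B^\circ\to U$, where $B^\circ$ is the complement of a divisor in $B$, and a coherent algebra $\CA$ on $X\times B$ extending $\CA^\circ$, with the following property. Near the generic point of each geometric fibre over $B$, the algebra $\CA$ is locally free, and its fibre at that point is simple with purely inseparable centre.
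\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of $k(U)$ and put $A:=\CA^\circ\otimes\Omega(X)$. Let $\mathfrak R$ be the space of valuation rings of $\Omega$ over $k$. It is quasi-compact, and it is the inverse limit of the projective models of the finite extensions of $k(U)$.

A {\it lattice} on an open subset of $\mathfrak R$ assigns to each $O$ an $O(X)$-submodule of $A$, which locally on $\mathfrak R$ is generated by a fixed finite set spanning $A$. A lattice on a quasi-compact open set $V$ extends to $\mathfrak R$. To see this, cover $V$ by finitely many open sets $V_i$ on which it has generators $a_{ij}$, where $V_i$ is the complement of the zero set of an ideal $I_i$ on some model. By the Nullstellensatz, $\sum I_i^ca_{ij}$ is an extension for large $c$.

A basis of a good order at $O$ spans a good order at all nearby points, since semisimplicity of the geometric generic fibre is constructible and stable under generisation. By Lemma \ref{lemloc}, $\mathfrak R$ is thus covered by finitely many quasi-compact open sets carrying lattices of good orders. For the first of them we take the preimage of $U$, with the orders given by $\CA^\circ$.

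Let $A_1,A_2$ be two such lattices, on $V_1,V_2$. Extend the lattice $A_1A_2$ from $V_1\cap V_2$ to $V_2$ and multiply it on the right by $A_2$. The reduction of the result is a module over the simple algebra $\bar A_2$, of the same dimension as $\bar A_2$, so it is free of rank one. The lattice is therefore locally of the form $aA_2$, and its ring of left multipliers $aA_2a^{-1}$ is a lattice of good orders on $V_2$. On $V_1\cap V_2$ it contains $A_1$. The inclusion is an isomorphism on reductions, since $\bar A_1$ is simple, so it is an equality. Thus $A_1$ extends to $V_1\cup V_2$, and by induction to $\mathfrak R$.

Finitely many local bases, structure constants and transition matrices describe the result. Choose a model $B$ over which they are defined. By flattening, we may suppose that the horizontal divisors along which these bases fail to be bases of $\CA^\circ$ contain no fibre of $X\times B\to B$. By \cite{dJ}, we may suppose that $B$ is smooth and that the preimage $B^\circ$ of $U$ is the complement of a divisor $\bigcup B_i$. We let $\CA$ be the sheaf of sections of $\CA^\circ$ which lie in the chosen order at the generic point of each $X\times B_i$.
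\end{proof}

\section{The number of moduli of a module}

We return to the notation of subsection \ref{ssM}. The algebra $\CA_b$ may be singular along a curve, so we count moduli only up to modifications along a curve.

\begin{lemma}\label{lemdim}
For every $\epsilon>0$ there is a constant $c$ with the following property. Let $\CF$ be an $H$-semistable module of rank $\leq r$ at a geometric point $\Spec\,\Omega\to B$. Then there are a curve $D$ of degree $\leq c$ and a module $\CF'\supseteq\CF$ such that:
\begin{itemize}
\item[{\rm (a)}] $\CF'=\CF$ outside $D$, and $(c_1(\CF')-c_1(\CF))\cdot H\leq c$;
\item[{\rm (b)}] the point of $B$, the module $\CF'$ and the cycle class $\ch_2(\CF)$ are defined over an algebraically closed subfield of transcendence degree $\leq(1+\epsilon)\Delta(\CF)+c$ over $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa\subseteq\Omega$ be the algebraic closure of the residue field of the point $b$. It suffices to bound transcendence degrees over $\kappa$. Our constants will depend on finitely many choices made over $\kappa$. These choices spread out, so by noetherian induction on $B$ the constants can be taken independent of $b$. We write $\CA$ for the double dual of $\CA_b$, a locally free algebra which acts on every reflexive module. Twisting $\CF$, we suppose that $c_1(\CF)$ is bounded.

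(1) {\it Choice of $D$.} We choose a reduced curve $D$ over $\kappa$ with three properties.

First, outside $D$ we have $\CA=\CA_b$, and this algebra is Azumaya over a smooth surface.

Second, the bimodule $\CA\otimes_\CO\CA$ has a filtration with $R^2$ torsion free quotients, each isomorphic to $\CA$ outside $D$. This is possible because the centre is purely inseparable, so that generically $\CA$ is the only simple bimodule.

Third, a fixed power of the ideal of $D$ kills $\CE xt^1_\CA(\CF,\cdot)$ for every reflexive module $\CF$. To arrange this, choose a finite, generically \'etale morphism from the spectrum of the centre of $\CA$ to $\mP^2$. Then $\CF$ is locally free over $\mP^2$, and $\CA$ is a separable algebra over the complement of a curve in $\mP^2$. Let $D$ contain the preimage of this curve, and clear the denominators of a separability idempotent.

Zero-cycles on $D$ depend, up to rational equivalence, on boundedly many parameters. So in (b) it suffices to treat $\CF'$.

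(2) {\it We may suppose that $\CF$ is reflexive.} Suppose that we have found the required module for $\CF^{\vee\vee}$. We let $\CF'$ agree with it near $D$ and with $\CF$ outside $D$. Locally outside $D$, Morita equivalence turns $\CF\subseteq\CF^{\vee\vee}$ into an inclusion $G\subseteq\CO^m$ on a smooth surface, with $m=\rk\,\CF/i_b$. Let $Z$ be the quotient and $j$ its total length. The tangent space of the Quot scheme has dimension
$$\dim\Hom(G,Z)=mj+\dim\Hom(Z,Z)\leq2mj\leq\Delta(\CF)-\Delta(\CF^{\vee\vee}).$$
This gives the reduction. By (L), we may also suppose that $\Delta:=\Delta(\CF)$ is large in terms of $\epsilon$.

(3) {\it Construction of $\CF'$.} Suppose that $h^0(\CF(D)|_D)>\epsilon\Delta$. The submodule of $\CF(D)|_D$ generated by the global sections is generically generated by boundedly many of them, so its $h^1$ is bounded. Replace $\CF$ by the double dual of the preimage of this submodule in $\CF(D)$. This raises $\chi$ by at least $\epsilon\Delta/2$.

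After $i$ such steps the module lies between $\CF$ and $\CF(iD)$. By (L), its Euler characteristic is bounded above in terms of $i$. Since $\chi(\CF)\geq-O(\Delta)$, the process stops after $O(1/\epsilon)$ steps. We obtain a reflexive $\CF'$ satisfying (a), with
$$\Delta(\CF')\leq\Delta+O_\epsilon(1),\qquad h^0(\CF'(D)|_D)\leq\epsilon\Delta.$$

Call a quantity {\it small} if it is $O(\epsilon\Delta)+O_\epsilon(1)$. On the normalisation of each component of $D$, the bundle $\CF'$ has small degree and small $h^0$. It therefore has a filtration by line bundles of small degree. Put $\CE:=\CE nd_\CO(\CF')$. It follows that $h^0$ and $h^1$ of $(\CE\otimes V)|_{aD}$ are small, for any fixed vector bundle $V$ and any fixed $a$.

(4) {\it The deformations of $\CF'$.} The sheaf $\CE xt^1_\CA(\CF',\CF')$ is the torsion subsheaf of the cokernel of the commutator map $\CE\to\CH om_\CO(\CA,\CE)$. By (1), it embeds in the restriction of this cokernel to $aD$, for a fixed $a$. So its $h^0$ is small.

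Put $\CK:=\CE nd_\CA(\CF')$, a saturated subsheaf of $\CE$. Consider the functor
$$\CN\mapsto\CH om_\CA(\CF',\CH om_\CA(\CN,\CF'))$$
on bimodules. It sends $\CA\otimes_\CO\CA$ to $\CE$ and $\CA$ to $\CK$. On the filtration in (1) it is exact up to a fixed power of the ideal of $D$: the steps split locally as left modules outside $D$, and the third property of $D$ applies to $\CF'$. So, for a fixed $a$, the sheaf $\CE(aD)$ has a filtration with $R^2$ quotients, each lying between $\CK$ and $\CK(2aD)$.

Since $\CK(2aD)/\CK$ embeds in $\CE(2aD)|_{2aD}$, each of these quotients has Euler characteristic at most $\chi(\CK)$ plus a small quantity. By Riemann-Roch, $\chi(\CE(aD))=-R^2\Delta(\CF')+O(1)$. Hence $-\chi(\CK)$ is at most $\Delta$ plus a small quantity.

Finally $h^0(\CK)\leq h^0(\CE)$, and the last quotient of the filtration gives $h^2(\CK)\leq h^2(\CE(-aD))$. Both are $O_\epsilon(1)$ by (L). Therefore
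$$\dim\Ext^1_\CA(\CF',\CF')\leq h^1(\CK)+h^0(\CE xt^1_\CA(\CF',\CF'))\leq(1+O(\epsilon))\Delta+O_\epsilon(1).$$
This number bounds the dimension of a miniversal deformation of $\CF'$, and hence the transcendence degree of a field of definition. Rescaling $\epsilon$ finishes the proof.
\end{proof}

\end{document}
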